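# Hopf's lemma without a sign condition, uniqueness, and Sturm's theorem for radial fractional Dirichlet problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fractional Lane–Emden problem in a ball has exactly one positive solution, in every dimension $N\ge2$, for every order $s\in(0,1)$ and every subcritical exponent. The key is a Hopf lemma for radial solutions with arbitrarily many sign changes. We also prove Sturm's oscillation theorem and the Hopf lemma for all separated eigenfunctions of all balls and annuli. In particular, we settle the conjecture of Djitte and Jarohs on second eigenfunctions of annuli.

## 1. Introduction

Throughout, $N\ge2$, $0<s<1$, $B$ is the unit ball of $\mathbb R^N$, and $\delta$ is the distance to the boundary. Solutions in a domain $\Omega$ are real weak solutions in $H^s(\mathbb R^N)$ that vanish outside $\Omega$.

For the Laplacian, a radial solution satisfies an ordinary differential equation. This gives three basic facts:

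- a nonzero radial solution of a linear Dirichlet problem has nonzero normal derivative, whatever its sign;
- the positive solution of $-\Delta u=u^p$ in a ball is unique [GNN];
- the $k$-th radial eigenfunction has exactly $k-1$ zeros.

For $(-\Delta)^s$ there is no such equation. Djitte and Jarohs [DJ] identified the lack of the first fact as the obstacle to showing that second eigenfunctions of annuli are nonradial. They overcame it for thin annuli and conjectured the result for all annuli. We prove fractional versions of all three facts.

### Previous results

*Hopf lemma.* For radial Schrödinger operators with nondecreasing potential in a ball, Fall and Weth [FW2] proved that the **second** radial eigenfunction $w$ changes sign once and has $w/\delta^s\ne0$ on the boundary. See also [DP], and [FLS] for the oscillation estimate in $\mathbb R^N$. These arguments depend on the nodal structure of second eigenfunctions.

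*Uniqueness.* Consider
$$(-\Delta)^su=u^p,\quad u>0\ \text{ in }B,\qquad 1<p<p_*:=\frac{N+2s}{N-2s}.\tag{1}$$
Uniqueness is known among least energy solutions [DP] and among solutions of Morse index one [FW2]. Among **all** positive solutions it is, to our knowledge, known only in dimension one [FW1] and in asymptotic ranges of the parameters [DIS, DMIS].

*Oscillation.* On an interval, Bañuelos and Kulczycki [BK] obtained the bound $2k-2$ on the number of zeros for $s=\frac12$. Zhang [Z] recently proved the exact count $k-1$ for all $s$. For balls of general dimension the count was known for $k\le2$ [FW2]. We know of no such theorem for annuli. With general potentials, Sturm's theorem is false [AC].

### New results

**Theorem 1 (Hopf lemma).** *Let $q\ge0$ be bounded and radial, with $(1-|x|^2)^{2s}q$ nonincreasing in $|x|$. If $w\not\equiv0$ is a radial solution of $(-\Delta)^sw=qw$ in $B$, then $w/\delta^s\neq0$ on $\partial B$.*

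Nothing is assumed about the sign or the Morse index of $w$.

**Theorem 2 (Uniqueness).** *For every $p\in(1,p_*)$, problem (1) has exactly one solution $u$. It is nondegenerate: the problem $(-\Delta)^sw=pu^{p-1}w$ in $B$ has only the zero solution.*

Now let $\Omega$ be an annulus $\{a<|x|<b\}$ with $a>0$, or a ball $\{|x|<b\}$, in which case we put $a=0$. Fix a homogeneous harmonic polynomial $Y\neq0$ of degree $\ell\ge0$. Let $\lambda_{\ell,1}\le\lambda_{\ell,2}\le\dots$ be the eigenvalues of $(-\Delta)^s$ in $\Omega$ with eigenfunctions $Y(x)u_{\ell,k}(|x|)$.

**Theorem 3 (Sturm's theorem).** *For each $\ell$ these eigenvalues are distinct. The profile $u_{\ell,k}$ has exactly $k-1$ zeros in $(a,b)$, all simple. The quotient $u_{\ell,k}/\delta^s$ is nonzero on each boundary sphere. In an annulus, the product of its two boundary values has sign $(-1)^{k-1}$.*

**Corollary 4.** *In every annulus, all second eigenfunctions are nonradial. For every $\tau\in(0,1)$, the second eigenvalue of $B\setminus\overline{B_\tau(x_0)}$, $|x_0|<1-\tau$, is maximal exactly when $x_0=0$.*

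The first statement of Corollary 4 needs only the Dirichlet–Neumann bracketing that Kwaśnicki and Wszoła [KW] applied to balls. The second then follows from [DJ, Theorem 1.3], whose only hypothesis is the first. We do not treat the equation $(-\Delta)^su+\lambda u=u^p$ with $\lambda\neq0$.

### Standard facts used

Let $\Omega$ be bounded and smooth. Solutions of the equations above are bounded. They are smooth in $\Omega$ when the coefficients are.

**(F1)** [RS1] If $(-\Delta)^sv\in L^\infty(\Omega)$, then $\|v\|_{C^s(\mathbb R^N)}\le C\|(-\Delta)^sv\|_{L^\infty(\Omega)}$, and $v/\delta^s$ is continuous on $\overline\Omega$.

**(F2)** [RS2, DFW] If $(-\Delta)^sv\in L^\infty(\Omega)\cap C^\infty(\Omega)$, then, with $\mathbf n$ the outer normal,
$$2\int_\Omega(x\cdot\nabla v)(-\Delta)^sv=(2s-N)\int_\Omega v(-\Delta)^sv-\Gamma(1+s)^2\int_{\partial\Omega}\Big(\frac v{\delta^s}\Big)^2x\cdot\mathbf n .$$

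**(F3)** Every solution $u$ of (1) is radial and decreasing [JW]. Every solution of the linearized problem at $u$ is radial [FW1].

## 2. Proof of Theorem 1

Put $n=N-1$, $\theta(x)=1-|x|^2$ and $\varrho=|x-y|^2/(\theta(x)\theta(y))$. After a change of variable, the classical formula [BGR] for the Green function of $(-\Delta)^s$ in $B$ reads
$$G(x,y)=\kappa_s\,[\theta(x)\theta(y)]^{s-N/2}\int_0^1t^{s-1}(\varrho+t)^{-N/2}\,dt,\qquad\kappa_s=\frac{\Gamma(N/2)}{4^s\pi^{N/2}\Gamma(s)^2}.\tag{2}$$
For $s=1$ the same formula gives the Green function of $-\Delta$. We write $GF=\int_BG(\cdot,y)F(y)\,dy$.

The standard bound $G(x,y)\le C\theta(x)^s|x-y|^{s-N}$ gives $|GF|\le C\|F\|_\infty\theta^s$. It also lets us pass to the boundary in (2). The spherical mean of $|z-y|^{-N}$ over $z\in\partial B$ is $1/\theta(y)$. Hence, for bounded radial $F$,
$$\frac{GF}{\theta^s}\Big|_{\partial B}=\frac{\kappa_s}{s}\int_B\theta^{s-1}F .\tag{3}$$

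The main idea is that, up to a weight, $G$ is a sum of Green functions of local operators with **positive** coefficients.

**Lemma 5.** *There are numbers $b_j>0$ and positive kernels $G_j$, $j\ge0$, such that*
$$G(x,y)=\sum_{j\ge0}b_j\,\theta(x)^{s-1}G_j(x,y)\,\theta(y)^{s-1}\qquad(x\ne y).\tag{4}$$
*For radial $h\in C_c^\infty(B)$, the function $y_j=G_jh$ is smooth and radial, and*
$$-\Delta y_j+\frac{4j(j+1)}{\theta^2}\,y_j=h\ \text{ in }B,\qquad y_j=O(\theta^{j+1}).\tag{5}$$

*Proof.* Let $L_j(t)=\frac1{j!}\partial_t^j[t^j(1-t)^j]$ be the Legendre polynomials on $[0,1]$. They satisfy
$$L_j(0)=1,\qquad\int_0^1L_j^2=\frac1{2j+1},\qquad-(t(1-t)L_j')'=j(j+1)L_j .$$
Write $(x)_j=x(x+1)\cdots(x+j-1)$. Integrating by parts $j$ times gives
$$R_j(\varrho):=\int_0^1\frac{L_j(t)\,dt}{(\varrho+t)^{N/2}}=\frac{(N/2)_j}{j!}\int_0^1\frac{t^j(1-t)^j\,dt}{(\varrho+t)^{N/2+j}}>0,$$
$$a_j:=\int_0^1t^{s-1}L_j(t)\,dt=\frac{(1-s)_j}{j!}\int_0^1t^{s-1}(1-t)^j\,dt>0 .$$
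For $\varrho>0$ the function $(\varrho+t)^{-N/2}$ is analytic on $[0,1]$. So its Legendre series $\sum(2j+1)R_j(\varrho)L_j(t)$ converges uniformly. Inserting it in (2) gives (4), with
$$G_j=\kappa_1[\theta(x)\theta(y)]^{1-N/2}R_j(\varrho),\qquad b_j=(2j+1)a_j\kappa_s/\kappa_1 .$$

To prove (5), let $\Delta_g$ be the Laplacian of the hyperbolic metric $4\theta^{-2}|dx|^2$. Conformal covariance gives
$$\Delta(\theta^{1-N/2}f)=4\theta^{-1-N/2}\Big(\Delta_g+\tfrac{N(N-2)}4\Big)f .$$
Since $\varrho=\sinh^2(\operatorname{dist}_g(x,y)/2)$, on functions of $\varrho$ we have
$$\Delta_g=\varrho(1+\varrho)\partial_\varrho^2+\tfrac N2(1+2\varrho)\partial_\varrho .$$
Direct differentiation shows that
$$\Big(\Delta_g+\tfrac{N(N-2)}4\Big)(\varrho+t)^{-N/2}=-\partial_t\Big(t(1-t)\,\partial_t(\varrho+t)^{-N/2}\Big).$$
Integrating against $L_j$, we get $\Delta_xG_j=4j(j+1)\theta(x)^{-2}G_j$ for $x\neq y$.

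Since $L_j(t)-1=O(t)$, both $R_j-R_0$ and $R_j'-R_0'$ are $O(R_0)$. Therefore $G_j-G_0$ and its gradient are $o(|x-y|^{1-N})$ as $x\to y$. So $G_j$ produces the same unit Dirac mass as the classical Green function $G_0$. This proves the equation in (5). The decay follows from $R_j(\varrho)=O(\varrho^{-N/2-j})$. ∎

**Proposition 6.** *Let $F\not\equiv0$ be bounded and radial, and put*
$$M(r)=\int_0^r\theta(\rho)^{s-1}F(\rho)\,\rho^n\,d\rho .$$
*If $M(1)=0$, then*
$$\int_0^1(GF)\,M\,\theta^{-1-s}\,r^n\,dr>0 .\tag{6}$$

*Proof.* First let $F\in C_c^\infty(B)$, and apply Lemma 5 with $h=\theta^{s-1}F$. By (4) and Fubini's theorem, the integral in (6) equals $\sum_jb_jT_j$, where
$$T_j=\int_0^1y_j\,M\,\theta^{-2}r^n\,dr .$$

For $j\ge1$ put $Y_j(r)=\int_0^ry_j\theta^{-2}\rho^n\,d\rho$. Integrating (5) gives $M=-r^ny_j'+4j(j+1)Y_j$. Since $y_j=O(\theta^2)$, we obtain
$$T_j=\frac12\int_0^1\big(r^{2n}\theta^{-2}\big)'\,y_j^2\,dr+2j(j+1)Y_j(1)^2\ \ge0 .$$

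For $j=0$ we have $y_0(r)=\int_r^1M\rho^{-n}\,d\rho$. This vanishes near $r=1$ because $M(1)=0$, so again there is no boundary term. Thus
$$\int_0^1(GF)M\theta^{-1-s}r^n\,dr\ \ge\ \frac{b_0}2\int_0^1\big(r^{2n}\theta^{-2}\big)'\Big(\int_r^1M\rho^{-n}\,d\rho\Big)^2dr .\tag{7}$$

Approximate a general $F$, boundedly and almost everywhere, by radial $F_i\in C_c^\infty(B)$ with $M_i(1)=0$. Then $|GF_i|+|M_i|\le C\theta^s$, so the left integrands are dominated by $C\theta^{s-1}$. Using Fatou's lemma on the right, we see that (7) holds for $F$. Its right side is positive because $M\not\equiv0$. ∎

*Proof of Theorem 1.* Put $F=qw$. Then $w=GF$ and $F\not\equiv0$. Suppose that $w/\delta^s=0$ on $\partial B$. By (3), $M(1)=0$.

Let $m=\theta^{2s}q$, which is nonincreasing, and let $r_0=\sup\{r<1:m(r)>0\}$. We have
$$M'=m\,w\,\theta^{-1-s}r^n,\qquad M=0\ \text{ on }[r_0,1].$$
For $R<r_0$, since $1/m$ is nondecreasing,
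$$\int_0^Rw\,M\,\theta^{-1-s}r^n\,dr=\int_0^R\frac{MM'}{m}\,dr\le\frac{M(R)^2}{2m(R)} .$$
On $(R,r_0)$ we have $m\le Cm(R)^{1/2}\theta^s$ and $|w|\le C\theta^s$. Hence
$$|M(R)|\le C\,m(R)^{1/2}\int_R^{r_0}\theta^{s-1}\,dr ,$$
so $M(R)^2/m(R)\to0$ as $R\uparrow r_0$. The integral in (6) is therefore at most $0$, a contradiction. ∎

## 3. Proof of Theorem 2

The reduction of nondegeneracy to a Hopf lemma, and the continuation in $p$, follow the scheme of [DIS, DP, FW1, FW2]. Theorem 1 makes that scheme apply to every solution.

**Step 1: nondegeneracy.** Let $u$ solve (1), and let $(-\Delta)^sw=pu^{p-1}w$. By (F3), $w$ is radial. Testing each equation with the other function gives $\int u^pw=0$.

Polarize (F2) at $u,w$. The left side becomes
$$\int_B(x\cdot\nabla u)\,pu^{p-1}w+(x\cdot\nabla w)\,u^p=\int_Bx\cdot\nabla(u^pw)=-N\int_Bu^pw=0 .$$
The volume term on the right also vanishes. So $(u/\delta^s)(w/\delta^s)=0$ on $\partial B$. By (3), $u/\delta^s>0$ there, and hence $w/\delta^s=0$. Theorem 1 applies with the decreasing function $q=pu^{p-1}$ and gives $w\equiv0$.

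**Step 2: a priori bounds.** Fix $p_1\in(1,p_*)$. We claim that every solution with $1<p\le p_1$ satisfies
$$\lambda_1(B)\le\|u\|_\infty^{p-1}\le C,\tag{8}$$
with constants depending only on $N,s,p_1$. The lower bound follows by testing with $u$.

Put $S=\int_Bu^p$. Since $u$ is decreasing, $\int_B\theta^{s-1}u^p\le CS$. So (F2) and (3) give
$$\Big(\frac{2N}{p+1}-N+2s\Big)\int_Bu^{p+1}\le CS^2 .$$
The bracket is bounded below by a positive constant. Hence $v=u/S$ is bounded in $H^s$, and therefore in $L^{p_*+1}$.

Next, $G\ge c$ on $B_{1/2}\times B_{1/2}$, and $\int_{B_{1/2}}u^p\ge2^{-N}S$. So $u\ge cS$ on $B_{1/2}$. This gives $S\ge cS^p$, that is, $S^{p-1}\le C$.

Since $\frac N{2s}(p_*-1)=p_*+1$, we can choose $\gamma>N/(2s)$ and $\epsilon\in(0,1)$ with $\gamma(p_1-1+\epsilon)\le p_*+1$. From $v=S^{p-1}G(v^p)$ and $G\le C|x-y|^{2s-N}$ we get
$$\|v\|_\infty\le C\big(1+\|v^{p_1}\|_{L^\gamma}\big)\le C\big(1+\|v\|_\infty^{1-\epsilon}\big).$$
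Thus $\|v\|_\infty\le C$, and (8) follows.

**Step 3: uniqueness for $p$ near $1$.** Let $u_i$ be solutions with exponents $p_i\to1$. Put $\Lambda_i=\|u_i\|_\infty^{p_i-1}$ and $v_i=u_i/\|u_i\|_\infty$, so that $v_i=\Lambda_iG(v_i^{p_i})$. By (8) and (F1), every subsequence has a further subsequence along which $v_i$ converges uniformly to a nonzero nonnegative eigenfunction. Hence $\Lambda_i\to\lambda_1(B)$.

Suppose that $u\ne\tilde u$ solve (1) with the same $p$. Since $\int u\tilde u\,(u^{p-1}-\tilde u^{p-1})=0$, the difference $z=u-\tilde u$ changes sign. It solves $(-\Delta)^sz=c(x)z$, where
$$0\le c\le p\max(\|u\|_\infty,\|\tilde u\|_\infty)^{p-1}.$$
Ground states of $(-\Delta)^s-c$ do not change sign, so the second eigenvalue of this operator is at most $0$. Thus $\sup c\ge\lambda_2(B)>\lambda_1(B)$. This is impossible for $p$ close to $1$.

**Step 4: continuation.** The solutions of (1) are the nonzero zeros of the $C^1$ map
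$$(u,p)\mapsto u-G(u_+^p)\qquad\text{on }C(\overline B)\times(1,p_*).$$
At a solution, the derivative in $u$ is the identity minus a compact operator. It is injective by Step 1, hence invertible. By (8) and (F1), the solutions with $p$ in a compact subinterval form a compact set.

By the implicit function theorem, the number of solutions is therefore finite and locally constant in $p$. By Step 3 it is at most one. A solution exists by minimizing the subcritical Sobolev quotient. ∎

## 4. Eigenfunctions of balls and annuli: signs

By Bochner's relation [DKK], the eigenvalue problem for $Y(x)u(|x|)$ in $\mathbb R^N$ is the radial problem in dimension $d=N+2\ell$. So from now on all functions are radial in $\mathbb R^d$, $d\ge2$. We write
$$n=d-1,\qquad\nu=\tfrac d2-1,\qquad A=-\Delta,\qquad\langle f,g\rangle=\int_0^\infty fg\,r^n\,dr .$$

We shall write an eigenfunction as a Bessel wave minus corrections of known sign. This strategy comes from the one-dimensional work [K, Z]. In an annulus the two boundaries interact and are not related by a symmetry. Lemmas 7 and 8 resolve this difficulty.

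For a homotopy argument we consider $\psi(A)$, where
$$\psi(t)=(1-\tau)t^s+\tau t,\quad0\le\tau\le1,\qquad t^s=c_s\int_0^\infty\frac t{t+m^2}\,m^{2s-1}dm .\tag{9}$$

### 4.1. Bracketing

Let $(\mu_k^D)^2$ and $(\mu_k^N)^2$ be the radial Dirichlet and Neumann eigenvalues of $A$ in $\Omega$, and put $\mu_0^D=0$. Write the $k$-th radial eigenvalue of $\psi(A)$ in $\Omega$ as $\psi(\mu_k^2)$, with $\mu_k>0$. Then
$$\mu_k^N\le\mu_k\le\mu_k^D<\mu_{k+1}^N,\qquad\text{and }\mu_k<\mu_k^D\text{ if }\tau<1 .\tag{10}$$
This is the bracketing of DeBlassie, Chen–Song and Nazarov; see [KW]. We recall the proof.

The upper bound follows from Jensen's inequality on the span of the first $k$ Dirichlet eigenfunctions. It is strict when $\psi$ is strictly concave.

For the lower bound, let $v$ vanish outside $\Omega$. Then
$$\langle(A+m^2)^{-1}v,v\rangle=\max_f\big(2\langle f,v\rangle-\|f'\|^2-m^2\|f\|^2\big).$$
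The maximum can only increase if the norms are restricted to $\Omega$. By (9), $\langle\psi(A)v,v\rangle\ge\langle\psi(A_{\rm Neu})v,v\rangle$, and the min–max principle applies.

Finally, $f\mapsto f'$ maps the nonconstant radial Neumann eigenfunctions onto the Dirichlet eigenfunctions of $A+n/r^2$, which is the sector of angular degree one. This gives $\mu_k^D<\mu_{k+1}^N$.

By (10), the radial eigenvalues are simple. Taking $d=N$, and using the strict upper bound in the sector of degree one, we also get
$$\lambda_{0,1}<\lambda_{1,1}<(\mu_2^N)^{2s}\le\lambda_{0,2}.$$
This proves Corollary 4.

### 4.2. The inner boundary

Let $\tau<1$, and let $u$ be the $k$-th radial eigenfunction. Put $\mu=\mu_k$ and $\lambda=\psi(\mu^2)$. For $\phi$ in the form domain of $\psi(A)$ on $\mathbb R^d$, define
$$\mathcal B(\phi)=\langle(\psi(A)-\lambda)u,\phi\rangle .$$
Then $\mathcal B$ is continuous on $H^1$, and $\mathcal B(\phi)$ depends only on the values of $\phi$ outside $\Omega$.

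In an annulus, fix a smooth $\chi$ equal to $1$ near $\{r\le a\}$ and to $0$ near $\{r\ge b\}$. In a ball put $\chi=0$.

**Lemma 7.** *Let $\Omega$ be an annulus. For $\gamma\ge n$ put*
$$\omega_\gamma(r)=\Big(\mu^2+\frac{(\gamma+1)(\gamma+n)}{r^2}\Big)r^{-\gamma},\qquad\mathcal N_\gamma=\int_a^bu\,\omega_\gamma\,dr .$$
*There is $c_0>0$, independent of $\gamma$, such that $-\mathcal N_\gamma\,\mathcal B(\chi r^{\gamma-n})\ge c_0$.*

*Proof.* Use the test function $\phi=r^{-n}\zeta$, where
$$\zeta=(\gamma+n)\frac ur-r^\gamma\int_r^\infty u\,\omega_\gamma\,d\rho .$$
It is a smooth multiple of $u$ plus a function in $H^1(\mathbb R^d)$, so it is admissible. It equals $-\mathcal N_\gamma r^{\gamma-n}$ for $r<a$ and vanishes for $r>b$. Hence $\mathcal B(\phi)=-\mathcal N_\gamma\mathcal B(\chi r^{\gamma-n})$.

Put $y=(A+m^2)^{-1}u$ and $z=(m^2+\mu^2)y-u$. Define
$$\mathcal B_m:=\Big\langle\Big(\frac A{A+m^2}-\frac{\mu^2}{\mu^2+m^2}\Big)u,\phi\Big\rangle=-\frac{m^2}{m^2+\mu^2}\int_0^\infty z\zeta\,dr .$$
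By (9),
$$\mathcal B(\phi)=(1-\tau)c_s\int_0^\infty\mathcal B_m\,m^{2s-1}dm+\tau\lim_{m\to\infty}m^2\mathcal B_m ,$$
where the last term is omitted if $\tau=0$. So it suffices to prove
$$\mathcal B_m\ge nm^2\int_0^\infty\frac{y'^2}r\,dr .\tag{11}$$
We prove (11) for every radial $u\in L^2(\Omega)$. By density and Fatou's lemma we may take $u\in C_c^\infty(\Omega)$. Then $y$ and $z$ are smooth and decay exponentially.

First, using $u=-y''-ny'/r+m^2y$,
$$\int_0^\infty zu'\,dr=-(m^2+\mu^2)\int_0^\infty y'u\,dr=(m^2+\mu^2)\Big(n\int_0^\infty\frac{y'^2}r\,dr+\frac{m^2}2y(0)^2\Big).\tag{12}$$
This is a resolvent form of the monotonicity formula in [FLS].

Next put $\eta=\zeta+u'$. Differentiation gives
$$\eta'-\frac\gamma r\eta=(\Delta+\mu^2)u=(A+m^2)z .\tag{13}$$
Define
$$W(r)=-r^\gamma\int_r^\infty z\rho^{-\gamma}\,d\rho,\qquad X(r)=-\int_1^\infty z(r\rho)\rho^{-\gamma-2}\,d\rho .$$
Then $W(0)=0$ and $z=W'-\gamma W/r=rX'-(\gamma+1)X$. We have
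$$\eta=m^2W-z'-(\gamma+n)X',$$
because both sides solve (13) and vanish at infinity. Multiply by $z$ and integrate, using $z(0)=-(\gamma+1)X(0)$:
$$\int_0^\infty z\eta\,dr=-m^2\gamma\int_0^\infty\frac{W^2}r\,dr-(\gamma+n)\int_0^\infty rX'^2\,dr-\frac{(\gamma+1)(n-1)}2X(0)^2\le0 .$$
Since $-\zeta=u'-\eta$, this and (12) give (11). ∎

In an annulus we can therefore normalize $u$ so that $\mathcal N_\gamma>0$ for all $\gamma\ge n$.

### 4.3. The outer boundary

Let $\mathsf I_m(r)=(mr)^{-\nu}I_\nu(mr)$ and $\mathsf K_m(r)=(mr)^{-\nu}K_\nu(mr)$. These are positive solutions of $\Delta f=m^2f$, increasing and decreasing respectively. The kernel of $(A+m^2)^{-1}$ is $m^{2\nu}\mathsf I_m(\min(r,\rho))\,\mathsf K_m(\max(r,\rho))$. Put
$$P(m)=m^{2\nu}\langle u,\mathsf I_m\rangle,\qquad\alpha(m)=-\mathcal B((1-\chi)\mathsf K_m),\qquad\beta(m)=-\mathcal B(\chi\mathsf I_m).$$
In a ball, $\beta=0$, and in the definition of $\alpha$ we cut off $\mathsf K_m$ near the origin.

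**Lemma 8.** *There is $\varepsilon\in\{\pm1\}$ such that $\varepsilon P>0$ and $\varepsilon\alpha>0$ on $(0,\infty)$. In an annulus, $\beta>0$, $\beta'>0$ and $\varepsilon=(-1)^{k-1}$.*

*Proof.* Let $\mathfrak s$ be the spectral measure of $u$ for $A$. It is absolutely continuous, and $\int(\psi-\lambda)\,d\mathfrak s=0$. So for every bounded, strictly decreasing $f$,
$$\int(\psi-\lambda)f\,d\mathfrak s=\int\big(\psi(t)-\psi(\mu^2)\big)\big(f(t)-f(\mu^2)\big)\,d\mathfrak s<0 .$$
With $y=(A+m^2)^{-1}u$, this gives
$$\mathcal B(y)=\int\frac{\psi-\lambda}{t+m^2}\,d\mathfrak s<0,\qquad\mathcal B(ry'+\nu y)=\int\Big(\frac{t\psi'}{t+m^2}-\frac{m^2(\psi-\lambda)}{(t+m^2)^2}\Big)d\mathfrak s>0 .$$
The second identity is an integration by parts in Fourier space, where $r\partial_r+\nu$ becomes $-\xi\cdot\nabla_\xi-\frac d2-1$. It holds for smooth $u$ and extends by density.

For $r\ge b$ we have $y=P(m)\mathsf K_m$. In a ball the first inequality therefore says $P\alpha>0$, which proves the lemma.

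In an annulus we also have $y=Q(m)\mathsf I_m$ for $r\le a$, for some $Q(m)$. Since $r\partial_r=m\partial_m$ on $\mathsf I_m$ and $\mathsf K_m$, the two inequalities become
$$P\alpha+Q\beta>0,\qquad P(m\alpha'+\nu\alpha)+Q(m\beta'+\nu\beta)<0 .\tag{14}$$
The function $\mathsf I_m$ is a power series in $(mr)^2$ with positive coefficients. Lemma 7 with $\gamma=n+2j$ shows that $\beta$ is a power series in $m^2$ with positive coefficients. So $\beta,\beta'>0$.

Multiply the first inequality in (14) by $\nu+m\beta'/\beta>0$ and subtract it from the second. The result is
$$P\cdot(\alpha/\beta)'<0 .$$
Thus $P$ has a constant sign $\varepsilon$, and $\varepsilon\alpha/\beta$ is strictly decreasing. As $m\to\infty$ we have $(1-\chi)\mathsf K_m\to0$ in $H^1$, so $\alpha/\beta\to0$. Hence $\varepsilon\alpha>0$.

To identify $\varepsilon$, we vary $\tau\in[0,1]$. The eigenvalues are upper semicontinuous in $\tau$, by min–max with smooth trial functions. If $\tau_i\to\tau$, the first $k$ normalized eigenfunctions are bounded in $H^s$. Along a subsequence they converge in $L^2$ to orthonormal eigenfunctions of the limit problem. Together with simplicity, this shows that $\mu$ and $\pm u\in L^2$ depend continuously on $\tau$.

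Consequently $\mathcal N_\gamma P(m)$ is continuous in $\tau$, and it is nonzero for $\tau<1$. At $\tau=1$ it has sign $(-1)^{k-1}$ for large $\gamma$ and $m$. This follows from the classical Sturm theorem, because the two weights concentrate at $a$ and $b$. ∎

In a ball we normalize $u$ so that $\varepsilon=1$. From now on $\tau=0$.

### 4.4. Boundary values

Let $e_a,e_b$ be the boundary values of $u/\delta^s$. By (F2),
$$\Gamma(1+s)^2\big(b^de_b^2-a^de_a^2\big)=2s\lambda\langle u,u\rangle ,$$
with no inner term in a ball. So $e_b\neq0$. Letting $m\to\infty$ in $\varepsilon P(m)>0$ shows that $\varepsilon e_b>0$.

In an annulus, suppose that $e_a=0$. Then $a^\gamma\mathcal N_\gamma=o(\gamma^{1-s})$ as $\gamma\to\infty$. Let
$$\phi_\gamma=\chi_0(\gamma(r-a))\,(r/a)^{\gamma-n},$$
where $\chi_0$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

The derivatives of $\phi_\gamma$ of order $j\le2$ are $O(\gamma^j)$, so $|A^s\phi_\gamma|\le C\gamma^{2s}$. Also $\int|\phi_\gamma|\,dr=O(1/\gamma)$. The singular integral formula therefore gives
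$$|A^s\phi_\gamma|\le C\gamma^{-1}(r-a)^{-1-2s}\qquad\text{for }a+2/\gamma\le r\le b .$$
Since $|u|\le C(r-a)^s$, for large $\gamma$ we get
$$a^{n-\gamma}\mathcal B(\chi r^{\gamma-n})=\langle u,(A^s-\lambda)\phi_\gamma\rangle=O(\gamma^{s-1}).$$
This contradicts Lemma 7. So $e_a\ne0$, and $e_a>0$ because $\mathcal N_\gamma>0$ for large $\gamma$.

This proves the boundary assertions of Theorem 3.

## 5. Counting the zeros

### 5.1. A decomposition

Cauchy's formula in the plane slit along $(-\infty,0]$ gives
$$\frac1{t^s-\lambda}=\frac c{t-\mu^2}+R(t),\qquad R(t)=\int_0^\infty\frac{\sigma(m)\,dm}{t+m^2},$$
where $c=\mu^{2-2s}/s$ and
$$\sigma(m)=\frac2\pi\,\frac{m^{1+2s}\sin\pi s}{m^{4s}-2\lambda m^{2s}\cos\pi s+\lambda^2}>0 .$$

Put $f=(A^s-\lambda)u$ and $U=u-R(A)f$. Then $(A-\mu^2)U=cf$, so $\Delta U+\mu^2U=0$ in $\Omega$. For radial $\phi\in C_c^\infty(\Omega)$,
$$-\mathcal B\big((A+m^2)^{-1}\phi\big)=m^{2\nu}\beta\,\langle\phi,\mathsf K_m\rangle+m^{2\nu}\alpha\,\langle\phi,\mathsf I_m\rangle .$$
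Each of the two terms is $O(m^{-2})$, since $\|(A+m^2)^{-1}\phi\|_{H^1}\le Cm^{-2}$. Also $\int_0^\infty\sigma m^{-2}\,dm<\infty$. Hence, in $\Omega$,
$$u=U-D,\qquad D=D_a+\varepsilon D_b,$$
$$D_a=\int_0^\infty\mathsf K_m\,\beta\,m^{2\nu}\sigma\,dm,\qquad D_b=\int_0^\infty\mathsf I_m\,|\alpha|\,m^{2\nu}\sigma\,dm .$$
By positivity and monotonicity in $r$, these integrals converge for all $r>a$ and all $r<b$ respectively. They may be differentiated there, because of the exponential behavior of $\mathsf K_m$ and $\mathsf I_m$ in $m$.

The functions $D_b$ and $\Delta D_b$ are positive and strictly increasing. In an annulus, $D_a$ and $\Delta D_a$ are positive and strictly decreasing.

### 5.2. The ball

Here $u=U-D_b$ and $U(b)=D_b(b-)>0$. By (10) and the classical Sturm theorem, $U$ has exactly $k-1$ zeros in $(0,b)$. Where $U\le0$ we have $u<0$.

On each component of $\{U>0\}\subset[0,b)$ we have $\Delta u=-\mu^2U-\Delta D_b<0$. So $r^nu'$ is strictly decreasing there.

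Moreover, $u$ is positive somewhere in each component. For the component ending at $b$, this follows from $e_b>0$. Any other component contains a critical point of $U$, possibly $r=0$. Since $U'^2+\mu^2U^2$ is nonincreasing, at that point $U\ge U(b)>D_b$.

It follows that each endpoint of a component at which $U=0$ accounts for exactly one zero of $u$. That zero is simple, and there are no others. So $u$ has exactly $k-1$ zeros.

### 5.3. The envelope in an annulus

We have $U\not\equiv0$, since $-D$ cannot be positive near $a$ and also have sign $\varepsilon$ near $b$. Put $\mathcal M=(J_\nu^2+Y_\nu^2)^{1/2}$. Then
$$U=E\sin\varphi,\qquad E=c_1r^{-\nu}\mathcal M(\mu r),\qquad\varphi'=\frac2{\pi r\mathcal M(\mu r)^2},\qquad\Delta E=(\varphi'^2-\mu^2)E,$$
with $c_1>0$. We use two classical facts [W, §§13.73–13.74]:
$$\mathcal M(x)^2=\frac8{\pi^2}\int_0^\infty K_0(2x\sinh t)\cosh(2\nu t)\,dt,\qquad x\mathcal M(x)^2\ge\frac2\pi\ \text{ for }\nu\ge\tfrac12 .$$
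In particular $E'<0$.

**Lemma 9.** *There is a function $H>0$, with $H'<0$ and $H(\infty)=0$, such that, as functions of $H$, $E$ is concave, $D_a$ is convex and $D_b$ is strictly convex. Consequently $D_a/E$ is nonincreasing in $r$.*

*Proof.* The last assertion follows from the others because $D_a$ and $E$ tend to $0$ as $H\to0$.

For $d\ge3$ take $H=r^{2-d}$. Then $\varphi'\le\mu$, so $\Delta E\le0$, while $\Delta D_a,\Delta D_b>0$.

For $d=2$, rescale so that $\mu=1$ and take
$$H=\mathcal M(r)^2=\int_0^\infty K_0(mr)h(m)\,dm,\qquad h(m)=\frac8{\pi^2\sqrt{m^2+4}} .$$
Then $E=c_1\sqrt H$ is concave. The function $-rH'$ is positive and decreasing, while $rD_b'$ is positive and strictly increasing. So $D_b$ is strictly convex in $H$.

Next, $dD_a/dH$ is the mean of $\beta\sigma/h$ under the probability measure proportional to $mK_1(mr)h(m)\,dm$. The function
$$K_1(e^x)=\tfrac12\int_{\mathbb R}\exp(t-e^x\cosh t)\,dt$$
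is log-concave by Prékopa's theorem. So $K_1(mr_2)/K_1(mr_1)$ is nonincreasing in $m$ when $r_2>r_1$. It follows that the mean of an increasing function is nonincreasing in $r$. Since $\beta$ is increasing, it remains to show that $\sigma/h$ is nondecreasing.

With $X=m^{2s}$ and $\kappa=-\cos\pi s$,
$$\frac{d\log(\sigma/h)}{d\log m}=1+\frac{m^2}{m^2+4}-T,\qquad T=2s\,\frac{X^2-1}{X^2+2\kappa X+1}.$$
If $m\le1$, then $T\le0$. If $s\le\frac12$, then $T\le2s/\sin\pi s\le1$. If $m>1$ and $s>\frac12$, then $0<2s-1\le\kappa\le1$, and
$$T\le\frac{(1+\kappa)X}{X+2\kappa}\le\max\Big\{1,\frac{2X}{X+2}\Big\}\le1+\frac X{X+4}\le1+\frac{m^2}{m^2+4}.\qquad∎$$

### 5.4. The count in an annulus

Let $Z$ be the number of zeros of $u$ in $(a,b)$, and let $\Phi=\varphi(b)-\varphi(a)$. By (10) and the classical Sturm theorem, $(k-1)\pi<\Phi<k\pi$. We show that all zeros are simple and that
$$(-1)^Z=\varepsilon,\qquad|\Phi-\pi Z|<\pi .\tag{15}$$
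This gives $Z\in\{k-1,k\}$, and then $Z=k-1$ because $\varepsilon=(-1)^{k-1}$.

**Case $\varepsilon=1$.** Here $D>0$. At both endpoints $D=U\le E$. Since $D-E$ is strictly convex in $H$, we have $D<E$ in $(a,b)$.

Each component of $\{U>0\}$ contains a point where $u>0$. For those ending at $a$ or $b$, this follows from §4.4. Any other component contains a point where $U=E>D$.

As in §5.2, $u<0$ outside these components, and $r^nu'$ is strictly decreasing on each of them. So the zeros of $u$ are simple, and $Z$ equals the number of zeros of $\sin\varphi$. Since $\sin\varphi>0$ at both endpoints, (15) follows.

**Case $\varepsilon=-1$.** Now $D'<0$ and $(\Delta D)'<0$. By Lemma 9, $g=D/E$ satisfies $g'<0$. It equals $\sin\varphi$ at both endpoints, so $|g|<1$ in $(a,b)$.

Cut $(a,b)$ at the points where $\sin\varphi=\pm1$. At these points $u=E(\sin\varphi-g)$ has the sign of $\sin\varphi$. Call a piece *rising* or *falling* according to the behavior of $\sin\varphi$.

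On a rising piece, $(u/E)'>0$. Such a piece contains no zero if it ends at $a$ or $b$. Otherwise it contains exactly one zero, which is simple.

On a falling piece $J$, the function $u$ is positive near the left end and negative near the right end. Where $\sin\varphi\ge0$ we have $U'<0$. Where $\sin\varphi<0$, the function $r^nU'$ is increasing. So $J'=\{U'<0\}\cap J$ is an initial subinterval of $J$.

On $J\setminus J'$ we have $u'=U'-D'>0$. On $J'$,
$$\big(r^{d+1}(u'/r)'\big)'=r^d(\Delta u)'=r^d\big(-\mu^2U'-(\Delta D)'\big)>0,$$
so $u'/r$ is a strictly convex function of $r^{-d}$. Thus $\{u'\le0\}\cap J$ is an interval, and $u'<0$ in its interior. So $u$ increases, decreases and increases again on $J$, where the first or last stage may be absent. It therefore has exactly one zero in $J$, and that zero is simple.

If there are $j$ falling pieces, then $Z=2j-1$. After adding a multiple of $2\pi$ to $\varphi$, we can write
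$$\varphi(a)=\tfrac\pi2+x,\qquad\varphi(b)=2j\pi-\tfrac\pi2-x',\qquad x,x'\in[-\pi,\pi).$$
The inequality $g(a)>g(b)$ reads $\cos x+\cos x'>0$, which means $|x|+|x'|<\pi$. Since $\Phi=\pi Z-x-x'$, we obtain (15).

This completes the proof of Theorem 3. ∎
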